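\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\vol}{\textup{vol}}
\newcommand{\Nef}{\textup{Nef}}
\newcommand{\Pef}{\textup{Psef}}
\newcommand{\Cl}{\textup{Cl}}
\newcommand{\Sym}{\textup{Sym}}
\newcommand{\rk}{\textup{rank}}
\newcommand{\N}{\textup{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sS}{\mathscr{S}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
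\numberwithin{equation}{section}

\begin{document}

\title{On the volume of divisors on varieties of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the volume of a big divisor on a variety of Fano type in terms of the dimension and of the largest multiple of an integral effective class that the divisor contains. The bound involves neither the singularities nor the Picard number.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $L$ be a $\Q$-Cartier $\Q$-divisor on a normal projective variety $X$ of dimension $n\ge 1$. The \emph{volume} of $L$ is
$$\vol(L)=\lim_{m}\frac{h^0\big(X,\sO_X(mL)\big)}{m^n/n!},$$
where $m$ runs through sufficiently divisible integers. It equals $L^n$ when $L$ is nef. A classical problem is to bound the degree $(-K_X)^n$ of a Fano variety.

For Fano manifolds with Picard number $1$, the work of Nadel \cite{nadel}, Campana \cite{campana}, and Koll\'ar, Miyaoka and Mori \cite{kmm} on rational curves gives $(-K_X)^n\le \big(n(n+1)\big)^n$. Ran and Clemens \cite{ran_clemens} used differential operators instead. They obtained bounds involving the Fano index for varieties with Picard number $1$, under restrictions on the singularities. Fujita \cite{fujita} proved the sharp bound $(n+1)^n$ for K-semistable Fano manifolds. Lyu and Zhang \cite{lyu_zhang} recently extended it to Fano manifolds with semistable tangent bundle, and also bounded the volume of any big line bundle under a semistability assumption. Gorenstein Fano fourfolds with Picard number $1$ are treated in \cite{bie_yu}. For $\varepsilon$-log canonical Fano varieties, the degree is bounded in terms of $n$ and $\varepsilon$ by \cite{birkar}, and the dependence on $\varepsilon$ is studied in \cite{bie_du_yu}.

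The bound of Nadel, Campana, and Koll\'ar, Miyaoka and Mori fails if either of its two assumptions is dropped. The degree of $\p(1,\ldots,1,a)$ is unbounded for fixed $n \ge 2$, and towers of projective bundles show that the $n^{\textup{th}}$ root of the degree of a Fano manifold is not bounded by any polynomial in $n$ (see \cite[Chapter 5]{debarre}). In both cases, $-K_X$ contains a large multiple of an effective divisor. We show that, up to a polynomial factor, this is the only way in which the degree can be large. The same holds for every big divisor.

We call an integral Weil divisor \emph{positive} if it is $\Q$-linearly equivalent to a nonzero effective $\Q$-divisor. Given a big $\Q$-divisor $L$, consider all decompositions
\begin{equation}\label{eq:decomposition}
L\sim_\Q \lambda_1E_1+\cdots+\lambda_kE_k+D,
\end{equation}
where the $E_j$ are positive, the $\lambda_j$ are nonnegative rational numbers, and $D$ is an effective $\Q$-divisor. Set
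$$\tau(L)=\sup\,\max_j\lambda_j\qquad\text{and}\qquad\sigma(L)=\sup\,\sum_j\lambda_j.$$
Taking degrees with respect to a very ample divisor shows that these numbers are finite. If $X$ is a Fano manifold with Picard number $1$, then $\tau(-K_X)=\sigma(-K_X)$ is its index.

\begin{thm}\label{thm:main}
Let $X$ be a variety of Fano type of dimension $n$, and let $L$ be a big $\Q$-Cartier $\Q$-divisor on $X$. Then
$$\vol(L)\le (n+1)^n\,\sigma(L)^n\qquad\text{and}\qquad \vol(L)\le (n+1)^n\,n!\,\tau(L)^n.$$
If $K_X$ is $\Q$-Cartier, then moreover
$$\vol(-K_X)\le (n+1)^n\,\sigma(-K_X)^{n-1}\qquad\text{and}\qquad \vol(-K_X)\le (n+1)^n\,n!\,\tau(-K_X)^{n-1}.$$
\end{thm}

\begin{rem}
In the first inequality, $n+1$ cannot be replaced with $n/4$ (see Example \ref{exmp:moduli}). In the last two, the exponent $n-1$ is optimal (see Example \ref{exmp:weighted}).
\end{rem}

We state three consequences. The first one requires no control on the Cartier index or on the discrepancies.

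\begin{cor}\label{cor:rank_one}
Let $X$ be a klt $\Q$-Fano variety of dimension $n$ such that $\Cl(X)$ has rank $1$. Let $A$ be an ample generator of $\Cl(X)$ modulo torsion. Then $-K_X\cdot A^{n-1}\le (n+1)^n$.
\end{cor}

\begin{cor}\label{cor:small_divisor}
Any $\Q$-factorial variety of Fano type of dimension $n$ carries a big integral Weil divisor of volume at most $(n+1)^n\,n!$.
\end{cor}

The next result extends the polynomial bound on the $n^{\textup{th}}$ root of the degree to singular varieties of any Picard number whose effective divisors are nef.

\begin{thm}\label{thm:nef_psef}
Let $X$ be a klt $\Q$-Fano variety of dimension $n$ with $\Nef(X)=\Pef(X)$. Let $e$ be a positive integer such that $eD$ is Cartier for every integral Weil divisor $D$ on $X$. Then
$$(-K_X)^n\le (n+1)^n\,\frac{(2n)!}{(n+1)!}\,e^{n-1}.$$
In particular, $(-K_X)^n\le\big(2n(n+1)\big)^n$ if $X$ is locally factorial.
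\end{thm}

\begin{rem}
These results fall short of the conjectured bound $(-K_X)^n\le (n+1)^n$ for Fano manifolds with Picard number $1$. For index $r$, they miss it by the factor $r^{n-1}$. Nor do they determine the growth of the maximal degree of Fano manifolds, since we do not bound $\tau(-K_X)$ in general.
\end{rem}

\medskip

Let us describe the proof. We deduce Theorem \ref{thm:main} from the following statement, in which the divisors $E_j$ are determinants of quotients of the tangent sheaf.

\begin{thm}\label{thm:flag}
Let $X$ be a normal $\Q$-factorial projective variety of dimension $n$, let $L$ be a big $\Q$-divisor on $X$, and let $0<v<\vol(L)$. Then there exist saturated subsheaves $T_X\supset\sF_1\supset\cdots\supset\sF_n=0$ with $\rk\, (T_X/\sF_j)=j$, and nonnegative rational numbers $\lambda_1,\ldots,\lambda_n$, such that
$$L-\sum_{j=1}^n\lambda_j\,c_1(T_X/\sF_j)\ \text{ is big}\qquad\text{and}\qquad v<(n+1)^n\prod_{i=1}^n(\lambda_i+\cdots+\lambda_n).$$
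\end{thm}

There are three steps. First, each movable curve class for which the slopes of $T_X$ are positive gives an upper bound for $\vol(L)$ (Lemma \ref{lemma:jets}). This is the jet counting argument of \cite{lyu_zhang}, which has its origin in \cite{ran_clemens} and \cite{fujita}, with the Harder--Narasimhan filtration in place of semistability. Second, we let the curve class vary. Convex duality turns the resulting family of bounds into a decomposition of $L$ (Lemma \ref{lemma:duality}). The duality between volumes of divisors and of curve classes is developed in \cite{lehmann_xiao}. The number of terms in our decomposition may depend on the Picard number. In the third step we reduce it to $n$ (Lemma \ref{lemma:uncrossing}), by the uncrossing technique of combinatorial optimization (see \cite{edmonds_giles}).

To pass from Theorem \ref{thm:flag} to Theorem \ref{thm:main}, we need the divisors $c_1(T_X/\sF_j)$ to be positive. This follows from a theorem of Ou \cite{ou}.

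\section{Notation and conventions}

All varieties are irreducible, reduced, and defined over $\mathbb{C}$. We refer to \cite{kollar_mori} for the singularities of pairs.

Let $X$ be a normal projective variety. It is \emph{of Fano type} if there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample. It is \emph{$\Q$-Fano} if $-K_X$ is $\Q$-Cartier and ample. We write $\Cl(X)$ for the divisor class group, $T_X$ for the tangent sheaf, and $\Omega_X^{[r]}$ for the sheaf of reflexive $r$-forms. The nef and pseudo-effective cones in the real N\'eron--Severi space $\N^1(X)$ are $\Nef(X)$ and $\Pef(X)$. The big classes form the interior of $\Pef(X)$.

Let $\sF$ be a torsion-free coherent sheaf on $X$, or on an open subset whose complement has codimension at least $2$. Then $c_1(\sF)\in\Cl(X)$ is the class of its determinant. The saturated subsheaves of $T_X$ correspond bijectively to the subspaces of its generic stalk. The \emph{corank} of such a subsheaf $\sF$ is the rank of $T_X/\sF$.

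\section{Slopes and volumes}

In this section and the next one, $X$ is a normal $\Q$-factorial projective variety of dimension $n$, and $L$ is a big $\Q$-divisor on $X$.

\begin{say}\label{say:slopes}
A class $\gamma\in\N_1(X)=\N^1(X)^*$ is \emph{movable} if it is nonnegative on $\Pef(X)$. If $\gamma$ is movable and nonzero, then $L\cdot\gamma>0$. The \emph{slope} of a nonzero torsion-free sheaf $\sF$ is $c_1(\sF)\cdot\gamma/\rk\,\sF$, and $\sF$ is \emph{semistable} if no nonzero subsheaf has larger slope. By \cite[Section 2 and Theorem 4.2]{gkp}, torsion-free sheaves have Harder--Narasimhan filtrations with respect to $\gamma$, and the reflexive tensor product of two semistable sheaves is semistable.

We denote by
$$\mu_1(\gamma)\le\cdots\le\mu_n(\gamma)$$
the slopes of the graded pieces of the Harder--Narasimhan filtration of $T_X$, each repeated as many times as the rank of the piece. If $j=n$ or $\mu_j(\gamma)<\mu_{j+1}(\gamma)$, then this filtration has a term $\sF$ of corank $j$, and
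$$c_1(T_X/\sF)\cdot\gamma=\mu_1(\gamma)+\cdots+\mu_j(\gamma).$$
\end{say}

\begin{lemma}\label{lemma:jets}
Let $\gamma$ be a movable class with $\mu_1(\gamma)>0$. Then
$$\vol(L)\le\Big(\frac{n+1}{n}\Big)^n\frac{(L\cdot\gamma)^n}{\mu_1(\gamma)\cdots\mu_n(\gamma)}.$$
\end{lemma}

\begin{proof}
Set $\ell=L\cdot\gamma>0$ and $\mu_i=\mu_i(\gamma)$. For $b\in\mathbb{N}^n$, set $\langle b,\mu\rangle=\sum b_i\mu_i$. We work on a smooth open subset $X^\circ$, with complement of codimension at least $2$, on which the graded pieces of the Harder--Narasimhan filtration of $T_X$ are locally free.

Let $\sG_1,\ldots,\sG_k$ be the duals of these pieces. They divide $\{1,\ldots,n\}$ into blocks $I_1,\ldots,I_k$, where $\sG_s$ has rank $\# I_s$ and slope $-\mu_i$ for $i\in I_s$. The sheaf $\Sym^j\,\Omega^1_{X^\circ}$ has a filtration whose graded pieces are the sheaves
$$\sS_a=\Sym^{a_1}\sG_1\otimes\cdots\otimes\Sym^{a_k}\sG_k\qquad\text{with } a_1+\cdots+a_k=j.$$
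Let $B_a$ be the set of $b\in\mathbb{N}^n$ such that $\sum_{i\in I_s}b_i=a_s$ for all $s$. The sheaf $\sS_a$ has rank $\#B_a$. It is a direct summand of a tensor product of semistable sheaves. By \ref{say:slopes}, it is semistable, and its slope is $-\langle b,\mu\rangle$ for any $b\in B_a$.

Let $m$ be a positive integer such that $mL$ is Cartier. Set $V=H^0\big(X,\sO_X(mL)\big)$ and $h=\dim V$. Set $\sK_0=V\otimes\sO_{X^\circ}$, and for $j\ge 1$ let $\sK_j$ be the kernel of the evaluation map from $\sK_0$ to the bundle of $(j-1)$-jets of $\sO_{X^\circ}(mL)$. Then $\sK_j=0$ for $j\gg0$, and
$$\sK_j/\sK_{j+1}\subset\Sym^j\,\Omega^1_{X^\circ}\otimes\sO_{X^\circ}(mL).$$
Refining this filtration, we obtain a finite filtration of $\sK_0$ with graded pieces $\sR_a\subset\sS_a\otimes\sO_{X^\circ}(mL)$. Choose a subset of $B_a$ with $\rk\,\sR_a$ elements, and let $B$ be the union of these subsets. Then $\#B=h$. Since $c_1(\sK_0)=0$, semistability gives
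$$0=\sum_a c_1(\sR_a)\cdot\gamma\le\sum_{b\in B}\big(m\ell-\langle b,\mu\rangle\big).$$
Set $u=\frac{n+1}{n}m\ell$, so that $u-m\ell=\frac{u}{n+1}$. We get
$$\frac{hu}{n+1}\le\sum_{b\in B}\big(u-\langle b,\mu\rangle\big)\le\sum_{b\in\mathbb{N}^n}\max\big(u-\langle b,\mu\rangle,0\big)=\frac{u^{n+1}}{(n+1)!\,\mu_1\cdots\mu_n}+O(u^n),$$
where the last equality follows by comparing the sum with the corresponding integral. Hence
$$h\le\frac{u^n}{n!\,\mu_1\cdots\mu_n}+O(m^{n-1}),$$
and we conclude by letting $m$ tend to infinity.
\end{proof}

\section{Flags of subsheaves of the tangent sheaf}

This section contains the proof of Theorem \ref{thm:flag}.

\begin{say}
A \emph{weighted family} $\Phi=(\sF_\alpha,\lambda_\alpha)_\alpha$ is a finite list of saturated subsheaves $\sF_\alpha\subset T_X$, with repetitions allowed, together with real numbers $\lambda_\alpha\ge0$. We set
$$c(\Phi)=\sum_\alpha\lambda_\alpha\,c_1(T_X/\sF_\alpha)\in\N^1(X).$$
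For $1\le i\le n$, we let $w_i(\Phi)$ be the sum of the $\lambda_\alpha$ such that $\sF_\alpha$ has corank at least $i$. Finally, we set $W(\Phi)=w_1(\Phi)\cdots w_n(\Phi)$.
\end{say}

\begin{lemma}\label{lemma:duality}
Let $0<v<\vol(L)$. There exists a weighted family $\Phi$ with rational weights such that $L-c(\Phi)$ is big and $v<(n+1)^nW(\Phi)$.
\end{lemma}

\begin{proof}
Consider the set
$$C=\big\{c(\Phi)+P\ \big|\ W(\Phi)\ge1,\ P\in\Pef(X)\big\}\subset\N^1(X).$$
It contains $c_1(T_X)$. It is convex, because $c$ and the $w_i$ are linear under concatenation and scaling of families, and the set $\{w\in\mathbb{R}_{\ge0}^n\,|\,w_1\cdots w_n\ge1\}$ is convex.

Choose real numbers $0<t'<t$ such that $v<(n+1)^nt'^n$ and $(n+1)^nt^n<\vol(L)$. We claim that $\frac1tL$ lies in the closure of $C$. If not, there is a class $\gamma\in\N_1(X)$, necessarily nonzero, such that
\begin{equation}\label{eq:separation}
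\frac1tL\cdot\gamma<\inf_{\xi\in C}\xi\cdot\gamma.
\end{equation}
The class $\gamma$ is movable since $C+\Pef(X)=C$. In particular, the infimum in \eqref{eq:separation} is positive. Set $\mu_i=\mu_i(\gamma)$.

Suppose first that $\mu_1\le0$. Then there is a saturated subsheaf $\sF\subset T_X$ of corank $r\ge1$ with $c_1(T_X/\sF)\cdot\gamma\le0$. Given $\varepsilon>0$, let $\Phi$ consist of $\sF$ with weight $\lambda$ and of the zero subsheaf with weight $\varepsilon$. For $\lambda\gg0$, we have
$$W(\Phi)=(\lambda+\varepsilon)^r\varepsilon^{n-r}\ge1\qquad\text{and}\qquad c(\Phi)\cdot\gamma\le\varepsilon\, c_1(T_X)\cdot\gamma.$$
Letting $\varepsilon$ tend to $0$, we see that the infimum in \eqref{eq:separation} is not positive, a contradiction.

Suppose now that $\mu_1>0$. Set $g=(\mu_1\cdots\mu_n)^{1/n}$, $w_i=g/\mu_i$ for $i\le n$, and $w_{n+1}=0$. Then $w_j-w_{j+1}\ge0$. Whenever this number is nonzero, the Harder--Narasimhan filtration of $T_X$ has a term of corank $j$, and we give it the weight $w_j-w_{j+1}$. The resulting family $\Phi$ satisfies $w_i(\Phi)=w_i$, so that $W(\Phi)=1$. By \ref{say:slopes},
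$$c(\Phi)\cdot\gamma=\sum_{j=1}^n(w_j-w_{j+1})(\mu_1+\cdots+\mu_j)=\sum_{i=1}^nw_i\mu_i=ng.$$
Thus $L\cdot\gamma<tng$ by \eqref{eq:separation}. Lemma \ref{lemma:jets} then gives $\vol(L)<(n+1)^nt^n$, contrary to the choice of $t$. This proves the claim.

The class $\frac1{t'}L-\frac1tL$ is big, and bigness is an open condition. By the claim, there is a class $\xi\in C$ such that $\frac1{t'}L-\xi$ is big. Multiplying the weights of a family defining $\xi$ by $t'$, we obtain a family $\Phi$ such that $L-c(\Phi)$ is big and $(n+1)^nW(\Phi)\ge(n+1)^nt'^n>v$. Both conditions are open in the weights, so we may take the weights to be rational.
\end{proof}

\begin{lemma}\label{lemma:uncrossing}
Let $\Phi$ be a weighted family with rational weights. There exists a weighted family $\Phi'$ with rational weights, whose sheaves are totally ordered by inclusion, such that $c(\Phi)-c(\Phi')$ is pseudo-effective and $W(\Phi')\ge W(\Phi)$.
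\end{lemma}

\begin{proof}
After scaling the weights and repeating some sheaves, we may assume that $\Phi$ consists of $N$ sheaves, each of weight $1$.

Suppose that two of them, $\sF$ and $\sG$, are not comparable. Let $r\le s$ be their respective coranks, and let $\sH$ be the saturation of $\sF+\sG$ in $T_X$. Then $\sH$ has corank $r-k$ for some $k\ge1$, and the saturated subsheaf $\sF\cap\sG$ has corank $s+k$. Let $\Phi_1$ be the family obtained by replacing $\sF$ and $\sG$ with $\sH$ and $\sF\cap\sG$. The exact sequence
$$0\to\sF\cap\sG\to\sF\oplus\sG\to\sF+\sG\to0$$
shows that $c(\Phi)-c(\Phi_1)=c_1(\sH)-c_1(\sF+\sG)$. This is the class of an effective divisor, since $\sF+\sG\subset\sH$ have the same rank.

Set $w_i=w_i(\Phi)$. When we pass to $\Phi_1$, the number $w_i$ decreases by $1$ for the $k$ indices $r-k<i\le r$, the number $w_j$ increases by $1$ for the $k$ indices $s<j\le s+k$, and the others do not change. For such $i$ and $j$, both $\sF$ and $\sG$ contribute to $w_i$ and neither contributes to $w_j$. Hence $w_i\ge w_j+2$, and
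$$(w_i-1)(w_j+1)\ge w_iw_j.$$
Pairing off these indices gives $W(\Phi_1)\ge W(\Phi)$.

The sum of the squares of the coranks is larger for $\Phi_1$ than for $\Phi$, and it is at most $Nn^2$. So the process stops after finitely many steps, with a totally ordered family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
By Lemmas \ref{lemma:duality} and \ref{lemma:uncrossing}, there is a totally ordered weighted family $\Phi$ with rational weights such that $L-c(\Phi)$ is big and $v<(n+1)^nW(\Phi)$. The members of corank $0$ contribute neither to $c(\Phi)$ nor to $W(\Phi)$, and we discard them. The others belong to a flag $\sF_1\supset\cdots\supset\sF_n=0$ of saturated subsheaves, where $\sF_j$ has corank $j$. Let $\lambda_j$ be the total weight of $\sF_j$ in $\Phi$. Then $w_i(\Phi)=\lambda_i+\cdots+\lambda_n$, and the theorem follows.
\end{proof}

The constant $(n+1)^n$ in Theorem \ref{thm:flag} cannot be lowered.

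\begin{exmp}
Let $L$ be a hyperplane in $X=\p^n$. Since $T_X$ is semistable, a torsion-free quotient of rank $j$ has degree at least $j\frac{n+1}{n}$. If $L-\sum\lambda_jc_1(T_X/\sF_j)$ is big, then
$$\sum_i(\lambda_i+\cdots+\lambda_n)=\sum_jj\lambda_j<\frac{n}{n+1}.$$
Hence $(n+1)^n\prod_i(\lambda_i+\cdots+\lambda_n)<1=\vol(L)$.
\end{exmp}

\section{Proof of Theorem \ref{thm:main}}

\begin{say}\label{say:fano_type}
Let $X$ be a variety of Fano type. We use the following known results.
\begin{enumerate}
\item There is a small birational morphism $X'\to X$ with $X'$ $\Q$-factorial and of Fano type. If $X$ is $\Q$-factorial, then it is a Mori dream space, and so any pseudo-effective $\Q$-divisor on $X$ is $\Q$-linearly equivalent to an effective one (see \cite[Corollaries 1.3.2 and 1.4.3]{bchm}).
\item The variety $X$ is rationally connected by \cite{zhang}. Therefore $H^0\big(X,\Omega_X^{[r]}\big)=0$ for all $r\ge1$ by \cite[Theorem 5.1]{gkkp}.
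\item Let $(Y,\Delta)$ be a $\Q$-factorial projective log canonical pair with $-(K_Y+\Delta)$ nef. Then $c_1(\sQ)$ is pseudo-effective for every torsion-free quotient $\sQ$ of $T_Y$ (see \cite[Theorem 1.4]{ou}).
\end{enumerate}
\end{say}

\begin{prop}\label{prop:positive}
Let $X$ be a $\Q$-factorial variety of Fano type, and let $\sQ$ be a torsion-free quotient of $T_X$ of rank $r\ge1$. Then any divisor in the class $c_1(\sQ)$ is positive.
\end{prop}

\begin{proof}
By \ref{say:fano_type}(3) and \ref{say:fano_type}(1), $c_1(\sQ)$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. We have to show that it is not a torsion element of $\Cl(X)$.

Suppose that it is, and let $f\colon Y\to X$ be the associated normal cyclic cover. The morphism $f$ is \'etale in codimension $1$, and $f^*c_1(\sQ)=0$ in $\Cl(Y)$. By \cite[Proposition 5.20]{kollar_mori}, $Y$ is of Fano type. The inclusion $\sQ^*\subset\Omega_X^{[1]}$ gives a nonzero map $\det\sQ^*\to\Omega_X^{[r]}$. Its reflexive pull-back is a nonzero section of $\Omega_Y^{[r]}$. This contradicts \ref{say:fano_type}(2).
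\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A small birational morphism identifies Weil divisors, linear equivalence, and canonical classes. Pulling back under such a morphism changes none of $\vol(L)$, $\sigma(L)$, and $\tau(L)$. By \ref{say:fano_type}(1), we may therefore assume that $X$ is $\Q$-factorial.

Let $0<v<\vol(L)$, and apply Theorem \ref{thm:flag}. Let $E_j$ be a Weil divisor in the class $c_1(T_X/\sF_j)$, and set $w_i=\lambda_i+\cdots+\lambda_n$. The $E_j$ are positive by Proposition \ref{prop:positive}, and $L-\sum\lambda_jE_j$ is big. We thus have a decomposition as in \eqref{eq:decomposition}, and hence
\begin{equation}\label{eq:weights}
w_i\le\sigma(L)\qquad\text{and}\qquad w_i\le(n-i+1)\,\tau(L).
\end{equation}
Since $v<(n+1)^nw_1\cdots w_n$, the first two inequalities follow by letting $v$ tend to $\vol(L)$.

Suppose now that $L=-K_X$. Since $E_n\sim-K_X$, the divisor $(1-\lambda_n)(-K_X)$ is big, and so
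\begin{equation}\label{eq:last_weight}
w_n=\lambda_n<1.
\end{equation}
Using \eqref{eq:weights} only for $i\le n-1$, we obtain the last two inequalities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank_one}]
Write $-K_X\sim_\Q qA$. Any positive divisor is $\Q$-linearly equivalent to $kA$ for some integer $k\ge1$, so that $\sigma(-K_X)=q$. Theorem \ref{thm:main} gives $q^nA^n\le(n+1)^nq^{n-1}$, that is, $-K_X\cdot A^{n-1}=qA^n\le(n+1)^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small_divisor}]
Let $H$ be a very ample divisor. Among the big integral Weil divisors, choose $L$ such that the positive integer $L\cdot H^{n-1}$ is minimal. Suppose that $\tau(L)>1$. Then $L\sim_\Q tE+D$ with $t>1$, $E$ positive, and $D$ effective. The integral divisor
$$L-E\sim_\Q\Big(1-\frac1t\Big)L+\frac1tD$$
is big and has smaller degree than $L$, a contradiction. Thus $\tau(L)\le1$, and Theorem \ref{thm:main} applies.
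\end{proof}

We end this section with examples that test the bounds of Theorem \ref{thm:main}.

\begin{exmp}\label{exmp:moduli}
Let $X$ be the moduli space of stable bundles of rank $2$ with fixed determinant of odd degree on a curve of genus $g\ge2$. It is a Fano manifold of dimension $n=3g-3$ whose Picard group is generated by an ample divisor $A$ (see \cite{ramanan}). Thus $\sigma(A)=1$. By \cite{thaddeus},
$$A^n=n!\ \frac{2\,(2^{2g-2}-2)\,\zeta(2g-2)}{\pi^{2g-2}}\ge n!\,\Big(\frac2\pi\Big)^{2n/3}>\Big(\frac n4\Big)^n.$$
\end{exmp}

\begin{exmp}\label{exmp:weighted}
Let $X=\p(1,\ldots,1,a)$ be of dimension $n\ge2$. Then $\sigma(-K_X)=\tau(-K_X)=n+a$, and
$$(-K_X)^n=\frac{(n+a)^n}{a}>(n+a)^{n-1}.$$
Letting $a$ tend to infinity shows that the exponent $n-1$ cannot be lowered.
\end{exmp}

\begin{exmp}
Let $L$ be a divisor of type $(1,\ldots,1)$ on $(\p^1)^n$. Then $\tau(L)=1$ and $\vol(L)=n!$. So the best constant in the second inequality of Theorem \ref{thm:main} lies between $n!$ and $(n+1)^n\,n!$. We do not know its order of growth.
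\end{exmp}

\begin{exmp}
Some positivity of $-K_X$ is needed. If $X$ is a K3 surface whose Picard group is generated by an ample divisor $L$, then $\sigma(L)=1$, while $L^2$ can be any positive even integer.
\end{exmp}

\section{Fano varieties with $\Nef(X)=\Pef(X)$}

In this section we prove Theorem \ref{thm:nef_psef}. The following lemma is the Hilbert polynomial argument of Kobayashi and Ochiai \cite{kobayashi_ochiai}, in several variables. See \cite{nef_complexity} for closely related inequalities.

\begin{lemma}\label{lemma:hilbert}
Let $X$ be a projective klt variety of dimension $n$. Let $M_1,\ldots,M_k$ be nef Cartier divisors on $X$, none of them numerically trivial, and let $m_1,\ldots,m_k$ be nonnegative integers. If $-K_X-\sum m_jM_j$ is nef and big, then $\sum m_j\le n$.
\end{lemma}

\begin{proof}
The function $P(x_1,\ldots,x_k)=\chi\big(X,\sO_X(-\sum x_jM_j)\big)$ is a polynomial of degree at most $n$. Let the $x_j$ be integers with $0\le x_j\le m_j$. Then $-K_X-\sum x_jM_j$ is nef and big, and the Kawamata--Viehweg vanishing theorem gives
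$$P(x)=h^0\big(X,\sO_X(-\textstyle\sum x_jM_j)\big).$$
This number is $1$ if $x=0$. Otherwise it is $0$, since $\sum x_jM_j$ is nef and not numerically trivial. Take the finite difference of $P$ of order $m_j$ in the variable $x_j$, for all $j$. Its value at $0$ is $\pm1$. Hence $\sum m_j\le\deg P\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nef_psef}]
The variety $X$ is $\Q$-factorial and of Fano type. Let $0<v<(-K_X)^n$. Apply Theorem \ref{thm:flag} to $L=-K_X$, and define $E_j$ and $w_i$ as in the proof of Theorem \ref{thm:main}. Set
$$M_j=eE_j\qquad\text{and}\qquad m_j=\lfloor\lambda_j/e\rfloor.$$
By Proposition \ref{prop:positive} and the assumption $\Nef(X)=\Pef(X)$, the $M_j$ are nef Cartier divisors that are not numerically trivial. The divisor $-K_X-\sum m_jM_j$ is big, and hence nef. Lemma \ref{lemma:hilbert} gives $\sum m_j\le n$, and therefore
$$w_i\le e\sum_{j=i}^n(m_j+1)\le e\,(2n-i+1).$$
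Together with \eqref{eq:last_weight}, this yields
$$v<(n+1)^n\prod_{i=1}^{n-1}e\,(2n-i+1)=(n+1)^n\,\frac{(2n)!}{(n+1)!}\,e^{n-1}.$$
We conclude by letting $v$ tend to $(-K_X)^n$. The last assertion follows from $\frac{(2n)!}{(n+1)!}\le(2n)^{n-1}$.
\end{proof}

\end{document}
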